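\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cM{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\fs{\mathfrak{s}}
\newcommand\eps{\varepsilon}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Char{\operatorname{Char}}
\newcommand\CPb{\overline{\mathbb{CP}}{}^2}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

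\begin{document}
\title{Witten's conjecture without simple type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed, smooth four-manifold with $b^1=0$ and odd $b^+\ge 3$. Starting from the $\SO(3)$-monopole cobordism formula of Feehan and Leness, and making no simple type assumption, we express the Donaldson invariants of $X$ in terms of its Seiberg--Witten invariants of all dimensions. The expression is the one predicted by Moore and Witten, up to a universal unit which depends only on $b^+$ and has no effect for manifolds of simple type. Consequently the two theories have the same basic classes, each invariant determines the other, and the two simple type conditions are equivalent.
\end{abstract}

\maketitle

\section{Introduction}

As in \cite{FL7}, a four-manifold $X$ is \emph{standard} if it is smooth, closed, connected and oriented, $b^1(X)=0$, and $b^+(X)$ is odd and at least three. From its Euler characteristic $e$ and signature $\si$ we form
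\[
c_1^2(X):=2e+3\si,\qquad \chi_h(X):=(e+\si)/4,\qquad c(X):=\chi_h(X)-c_1^2(X).
\]
Let $\Char(X)$ be the set of characteristic elements of $H^2(X;\ZZ)/\text{torsion}$. For $K\in\Char(X)$ and $w\in H^2(X;\ZZ)$, put
\[
n(K):=\tfrac18\bigl(K^2-c_1^2(X)\bigr),\qquad \eps(w,K):=\tfrac12(w^2+w\cdot K).
\]
Both are integers, and $2n(K)$ is the expected dimension of the Seiberg--Witten moduli space. We write $SW'_X(K)$ for the sum of the Seiberg--Witten invariants of the spin$^c$ structures whose first Chern class maps to $K$. The support $B(X)$ of $SW'_X$ is the set of \emph{Seiberg--Witten basic classes}, and $X$ has \emph{Seiberg--Witten simple type} if $n(K)=0$ for all $K\in B(X)$. This follows from the usual condition on individual spin$^c$ structures, and is the same condition when $H_1(X;\ZZ)=0$. The notation for Donaldson invariants is recalled in \S\ref{subsec:Don}.

We state Witten's conjecture in its two-sided form, as it appears in \cite{FL2b}.

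\begin{conj}[Witten's conjecture \cite{Witten}]
\label{conj:W}
A standard four-manifold $X$ has Kronheimer--Mrowka simple type if and only if it has Seiberg--Witten simple type. In that case the two sets of basic classes agree and
\begin{equation}
\label{eq:W}
D^w_X\bigl((1+\tfrac x2)e^h\bigr)=2^{2-c(X)}e^{Q_X(h)/2}\sum_{K\in B(X)}(-1)^{\eps(w,K)}SW'_X(K)e^{\langle K,h\rangle}.
\end{equation}
\end{conj}

Feehan and Leness \cite{FL7,FL8} used the $\SO(3)$-monopole cobordism to prove the half of this conjecture in which Seiberg--Witten simple type is assumed. We remove that assumption. To state the result, let
\[
\theta_3:=\sum_{j\in\ZZ}q^{j^2/2},\qquad \theta_4:=\sum_{j\in\ZZ}(-1)^jq^{j^2/2},\qquad E_2:=1-24\sum_{j\ge1}\frac{jq^j}{1-q^j},
\]
and define four elements of $\QQ[[q]]$ by
\begin{equation}
\label{eq:Series}
\begin{aligned}
\vartheta&:=\sum_{k\ \mathrm{odd}}q^{(k^2-1)/8}=2+2q+\cdots,
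&\mu&:=(\theta_3\theta_4)^{-1}=1+4q+\cdots,\\
u&:=\mu^2(\theta_3^4+\theta_4^4)=2+64q+\cdots,
&T&:=\tfrac16(u+\mu^2E_2)=\tfrac12+8q+\cdots.
\end{aligned}
\end{equation}
We denote the constant term of a Laurent series by $[\,\cdot\,]_{q^0}$.

\begin{thm}
\label{thm:Main}
The $\SO(3)$-monopole cobordism formula (Theorem \ref{thm:Cobordism}) implies that there are power series $\Phi_\chi\in1+q\QQ[[q]]$, one for each integer $\chi\ge2$, with the following property. For every standard four-manifold $X$, all $w\in H^2(X;\ZZ)$ and $h\in H_2(X;\RR)$, and all integers $\delta\ge 2m\ge0$ with $\delta\equiv-w^2-3\chi_h(X)\pmod4$,
\begin{multline}
\label{eq:Main}
D^w_X(h^{\delta-2m}x^m)=4\sum_{K\in B(X)}(-1)^{\eps(w,K)}SW'_X(K)\\
\times\sum_{i+2k=\delta-2m}\frac{(\delta-2m)!}{i!\,k!}
\left[\frac{\Phi_{\chi_h(X)}\,u^m\mu^iT^k}{q^{n(K)}\,\vartheta^{c(X)}}\right]_{q^0}
\langle K,h\rangle^iQ_X(h)^k.
\end{multline}
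\end{thm}

Mu\~noz \cite{MuBasic,MuHigher} defined basic classes for the Donaldson invariants of manifolds that need not have simple type, and attached an order $d(K)$ to each of them (see \S\ref{subsec:Don}). Theorem \ref{thm:Main} identifies these objects.

\begin{cor}
\label{cor:Main}
Assume Hypothesis \ref{hyp:Gluing} and let $X$ be any standard four-manifold.
\begin{enumerate}
\item The set of Donaldson basic classes is $B(X)$, and $d(K)=2n(K)$ for all $K\in B(X)$.
\item The Donaldson invariants of $X$ vanish identically if and only if $B(X)$ is empty. Otherwise their order of finite type is $1+\max_{K\in B(X)}n(K)$.
\item For each $w$, the invariants $D^w_X$ and $SW'_X$ determine one another, given the intersection form.
\item Conjecture \ref{conj:W} holds for $X$ in both directions. In particular, if $X$ has Kronheimer--Mrowka simple type, then all its Kronheimer--Mrowka basic classes satisfy $K^2=2e+3\si$.
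\end{enumerate}
\end{cor}

These results have two limitations. First, the cobordism formula is proved in \cite{FL5} under a hypothesis on local gluing maps, Hypothesis \ref{hyp:Gluing}. Our results depend on it, as do those of \cite{FL7,FL8}. Second, we determine only the constant term of $\Phi_\chi$, whereas the formula of Moore and Witten \cite[\S7]{MW} is \eqref{eq:Main} with one specific choice of that series. The higher coefficients are not needed for Corollary \ref{cor:Main}, and Remark \ref{rmk:Limit} shows that the inputs to our proof cannot determine them.

We know of no standard four-manifold that fails either simple type condition. By Corollary \ref{cor:Main}, under Hypothesis \ref{hyp:Gluing} a counterexample to one of the two simple type conjectures is a counterexample to the other.

\subsection{Background}
The approach to Conjecture \ref{conj:W} through $\SO(3)$ monopoles was proposed by Pidstrigach and Tyurin \cite{PT}. In \cite{FL5}, Feehan and Leness obtained from it a formula for the Donaldson invariants of an arbitrary standard four-manifold, with universal but unknown coefficients. For manifolds of Seiberg--Witten simple type, they computed many of these coefficients from examples in \cite{FL6}. They showed in \cite{FL7} that the rest do not contribute if $X$ has superconformal simple type in the sense of \cite{MMP}, and they established that property in \cite{FL8} by a further analysis of the cobordism. For complex projective surfaces, G\"ottsche, Nakajima and Yoshioka \cite{GNY} derived \eqref{eq:W} from Mochizuki's formula. All of these derivations concern manifolds of Seiberg--Witten simple type.

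Without simple type, the closest earlier work is that of Mu\~noz. He proved a general structure theorem in \cite{MuBasic}; an unpublished note of Kronheimer and Mrowka \cite{KMNote} also discusses the structure of the invariants in this setting. In \cite{MuNon} he showed, unconditionally, that the Donaldson invariants have the modular shape of \eqref{eq:Main}, with an undetermined series in $q$ attached to each Donaldson basic class. What is new in Theorem \ref{thm:Main} is the relation of those classes and series to Seiberg--Witten theory.

Our proof develops an argument of Kronheimer and Mrowka \cite[Corollary 7]{KMP}. They restrict the cobordism formula to the kernel of its auxiliary class $\La$, replace $\La$ by large multiples, and compare the outcome with their structure theorem. They assume simple type and the existence of a tight surface, which supplies a class $\La$ orthogonal to all basic classes. We instead use Mu\~noz's structure theorem and make $\La$ orthogonal to one class at a time. An algebraic lemma then separates the contribution of that class from all the others. This allows two manifolds to be compared class by class, so no example with $n(K)>0$ is needed. The use of blow-up formulas to constrain universal coefficients goes back to G\"ottsche \cite{Go} and is also central to \cite{FL6,FL7}. Superconformal simple type plays no role in our argument.

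\subsection{Outline}
Section \ref{sec:Prelim} collects the results we need about the two invariants. It encodes the Donaldson invariants by coefficients $\ga^w_{X,K}$ that transform simply under blow-up. Section \ref{sec:Cobordism} states the cobordism formula and restricts it to a hyperplane. Section \ref{sec:Coeff} contains the separation lemma and the main step, Proposition \ref{prop:Key}, which shows that $\ga^w_{X,K}$ is a universal multiple of $SW'_X(K)$. Section \ref{sec:Proofs} determines how that multiple depends on $n(K)$ and completes the proofs.

\section{Preliminaries}
\label{sec:Prelim}

Each manifold carries a fixed homology orientation, which its blow-ups inherit. For $\widetilde X=X\#\CPb$, we denote the exceptional class by $e$ and its Poincar\'e dual by $e^*$, and we regard the (co)homology of $X$ as a summand of that of $\widetilde X$. Then $\chi_h(\widetilde X)=\chi_h(X)$ and $c(\widetilde X)=c(X)+1$. The elements of $\Char(\widetilde X)$ are the classes $K+ke^*$ with $K\in\Char(X)$ and $k$ odd, and
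\[
n(K+ke^*)=n(K)-(k^2-1)/8.
\]

\subsection{Seiberg--Witten invariants}
\label{subsec:SW}
The set $B(X)$ is finite, $n(K)\ge0$ on $B(X)$, and by \cite[Corollary 6.8.4]{Morgan},
\begin{equation}
\label{eq:Conj}
SW'_X(-K)=(-1)^{\chi_h(X)}SW'_X(K).
\end{equation}

\begin{thm}[Blow-up formula for Seiberg--Witten invariants]
\label{thm:SWBlowUp}
\cite{FSImm}, \cite[Theorem 14.1.1]{Froyshov}
Let $X$ be standard, $K\in\Char(X)$, and $k$ odd. Then $SW'_{\widetilde X}(K+ke^*)$ equals $SW'_X(K)$ if $n(K+ke^*)\ge0$, and is zero otherwise.
\end{thm}

The invariant is defined by evaluating the $n(K)$-th power of a degree-two class on the moduli space. We give this class the sign for which Theorem \ref{thm:SWBlowUp} holds as stated. The other choice multiplies $SW'_X(K)$ by $(-1)^{n(K)}$, which does not affect the form of Theorem \ref{thm:Cobordism} below.

\subsection{Donaldson invariants}
\label{subsec:Don}
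Let $Q_X$ be the intersection form and $x\in H_0(X;\ZZ)$ the class of a point. The Donaldson invariant $D^w_X$ of \cite{KMStructure} is a linear functional on $\Sym(H_0(X)\oplus H_2(X))$, which we extend to complex coefficients. It vanishes on $h^{\delta-2m}x^m$ unless
\begin{equation}
\label{eq:Degree}
\delta\equiv-w^2-3\chi_h(X)\pmod4.
\end{equation}
The \emph{order of finite type} of $X$ is the least $N\ge0$ such that $D^w_X((x^2-4)^Nz)=0$ for all $w$ and $z$. \emph{Kronheimer--Mrowka simple type} means that $N\le1$.

\begin{thm}[Structure theorem]
\label{thm:Munoz}
\cite[Theorem 6]{MuBasic}
Let $X$ be standard and $w\in H^2(X;\ZZ)$. Then $D^w_X(e^{h+\la x})=\cD_+(h,\la)+\cD_-(h,\la)$, where
\begin{align*}
\cD_+(h,\la)&=e^{Q_X(h)/2+2\la}\sum_K p_K(h,\la)e^{\langle K,h\rangle},\\
\cD_-(h,\la)&=e^{-Q_X(h)/2-2\la}\sum_K p^-_K(h,\la)e^{\sqrt{-1}\langle K,h\rangle}.
\end{align*}
The sums run over a finite subset of $\Char(X)$, the $p_K$ and $p_K^-$ are polynomials, and the $p_K$ have rational coefficients.
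\end{thm}

The exponentials in this expansion are linearly independent over the polynomials, so the expansion is unique. The \emph{Donaldson basic classes} are the $K$ with $p_K\neq0$. For manifolds of Kronheimer--Mrowka simple type they are the basic classes of \cite{KMStructure}. The order $d(K)$ of \cite{MuHigher} is twice the largest $j$ for which $K$ still occurs in the expansion of $D^w_X((x^2-4)^je^{h+\la x})$.

By \eqref{eq:Degree} and uniqueness,
\[
\cD_-(h,\la)=(\sqrt{-1})^{w^2+3\chi_h(X)}\,\cD_+(\sqrt{-1}h,-\la).
\]
Hence, in the degrees allowed by \eqref{eq:Degree}, the Taylor coefficients of $D^w_X(e^{h+\la x})$ are those of $2\cD_+$.

\begin{thm}[Blow-up formula for Donaldson invariants]
\label{thm:FS}
\cite{FSBlowUp}
Let $X$ be standard and $z\in\Sym(H_0(X)\oplus H_2(X))$. For $j=0,1$,
\[
D^{w+je^*}_{\widetilde X}(z\exp(te))=D^w_X(zB_j(x,t)),
\]
where $B_0=e^{-xt^2/6}\si_*(t)$ and $B_1=e^{-xt^2/6}\si(t)$ belong to $\QQ[x][[t]]$. Here $\si(t)$ is the Weierstrass sigma function for the cubic
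\[
4y^3-4\Bigl(\frac{x^2}3-1\Bigr)y-\frac{8x^3-36x}{27},
\]
and $\si_*(t)$ is the associated sigma function belonging to the root $-x/3$.
\end{thm}

As is noted in the introduction of \cite{FSBlowUp}, simple connectivity is not needed for this theorem.

\subsection{Modular form of the blow-up formula}
The following rewriting of Theorem \ref{thm:FS} is well known; compare \cite{Go,MuNon}.

\begin{lem}
\label{lem:Theta}
For $j=0,1$, and with the series \eqref{eq:Series},
\[
B_j(u,t)=\frac{e^{-Tt^2}}{\vartheta}\sum_{k\ \mathrm{odd}}(-1)^{\eps(je^*,ke^*)}q^{(k^2-1)/8}e^{\mu\langle ke^*,te\rangle}.
\]
\end{lem}

\begin{proof}
We use the classical formulas of \cite[Chapter XXI]{WW}. Write $q=e^{2\pi\sqrt{-1}\tau}$ and take the lattice with half-periods $\omega$ and $\omega\tau$, where $\pi/(2\omega)=-\sqrt{-1}\mu$. The root $e_1=\wp(\omega)$ and the other roots $e_2,e_3$ of its cubic satisfy
\[
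e_1=-\tfrac13\mu^2(\theta_3^4+\theta_4^4)=-\tfrac u3,\qquad (e_1-e_2)(e_1-e_3)=\mu^4\theta_3^4\theta_4^4=1.
\]
Together with $e_1+e_2+e_3=0$, these equations identify the cubic with that of Theorem \ref{thm:FS} for $x=u$.

The quasi-period $\eta$ belonging to $\omega$ satisfies $\eta/(2\omega)=-\mu^2E_2/6$. The expressions for the sigma functions in terms of theta functions, with Jacobi's identity $\theta_1'=\theta_2\theta_3\theta_4$, therefore give
\begin{align*}
\si_*(t)&=e^{-\mu^2E_2t^2/6}\,\vartheta^{-1}\sum_{k\ \mathrm{odd}}q^{(k^2-1)/8}e^{k\mu t},\\
\si(t)&=e^{-\mu^2E_2t^2/6}\,\vartheta^{-1}\sum_{k\ \mathrm{odd}}(-1)^{(k-1)/2}q^{(k^2-1)/8}e^{k\mu t}.
\end{align*}
Multiply by $e^{-ut^2/6}$ and replace $k$ by $-k$. The lemma follows because $\langle ke^*,te\rangle=-kt$ and $\eps(e^*,ke^*)=(-k-1)/2$.
\end{proof}

Consider the $\CC[[q]]$-module
\[
\cM:=\CC((q))/q\CC[[q]].
\]
Each of its elements is annihilated by a power of $q$, and $[\,\cdot\,]_{q^0}$ is well defined on it.

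\begin{lem}
\label{lem:Gamma}
Let $X$ be standard, $w\in H^2(X;\ZZ)$, and $K\in\Char(X)$. There is a unique polynomial $\ga^w_{X,K}$ on $H_2(X;\CC)$, with coefficients in $\cM$, such that the term of $\cD_+$ indexed by $K$ equals
\begin{equation}
\label{eq:Gamma}
2(-1)^{\eps(w,K)}\Bigl[\vartheta^{-c(X)}\ga^w_{X,K}(h)\,e^{\la u+TQ_X(h)+\mu\langle K,h\rangle}\Bigr]_{q^0}.
\end{equation}
It is defined over $\QQ$, and it is non-zero exactly when $K$ is a Donaldson basic class. For $j=0,1$ and $k$ odd,
\begin{equation}
\label{eq:GammaBlowUp}
\ga^{w+je^*}_{\widetilde X,K+ke^*}(h+te)=q^{(k^2-1)/8}\,\ga^w_{X,K}(h).
\end{equation}
\end{lem}

\begin{proof}
The map $\beta\mapsto[\beta e^{\la(u-2)}]_{q^0}$ sends $q^{-j}$ to a polynomial in $\la$ of degree exactly $j$, so it is an isomorphism $\cM\to\CC[\la]$. Thus $p_K=[\hat p_K(h)e^{\la(u-2)}]_{q^0}$ for a unique polynomial $\hat p_K$ with coefficients in $\cM$. The condition on $\ga^w_{X,K}$ becomes
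\[
\hat p_K=2(-1)^{\eps(w,K)}\vartheta^{-c(X)}\exp\bigl((T-\tfrac12)Q_X+(\mu-1)K\bigr)\,\ga^w_{X,K}.
\]
The exponent is divisible by $q$. Hence the factor multiplying $\ga^w_{X,K}$ acts as an automorphism, defined over $\QQ$, of the space of polynomials with coefficients in $\cM$. This proves all the assertions except \eqref{eq:GammaBlowUp}.

By Theorem \ref{thm:FS}, the generating series of $\widetilde X$ is obtained from that of $X$ by applying $B_j(\partial_\la,t)$. Each coefficient of this operator preserves $e^{2\la}\CC[\la]$ and $e^{-2\la}\CC[\la]$, so the same relation holds between the two series $\cD_+$. Inside the bracket in \eqref{eq:Gamma}, $\partial_\la$ acts as multiplication by $u$. Now substitute Lemma \ref{lem:Theta}, in which only finitely many $k$ contribute. We have $Q_{\widetilde X}(h+te)=Q_X(h)-t^2$ and $c(\widetilde X)=c(X)+1$, and $\eps$ is additive under orthogonal sums. So \eqref{eq:GammaBlowUp} follows from uniqueness.
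\end{proof}

\section{$\SO(3)$ monopoles and the cobordism formula}
\label{sec:Cobordism}

The analytic assumption behind the cobordism formula is the following. Its precise form is \cite[Hypothesis 7.8.1]{FL5}, and it enters this article only through Theorem \ref{thm:Cobordism}.

\begin{hyp}[Local gluing maps]
\label{hyp:Gluing}
For each Seiberg--Witten moduli space $M_\fs$ and each stratum $\Sigma\subset\Sym^\ell(X)$, the local gluing map of \cite{FL3} continuously parametrizes a neighborhood of $M_\fs\times\Sigma$ in the Uhlenbeck compactification of the moduli space of $\SO(3)$ monopoles.
\end{hyp}

\begin{thm}[$\SO(3)$-monopole cobordism formula]
\label{thm:Cobordism}
\cite[Theorem 1]{FL5}
Assume Hypothesis \ref{hyp:Gluing}. Let $X$ be standard and let $w,\La\in H^2(X;\ZZ)$ satisfy $w-\La\equiv w_2(X)\pmod2$. Let $\delta\ge2m\ge0$ be integers satisfying \eqref{eq:Degree} and
\[
\delta<\La^2+c(X)+4\chi_h(X).
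\]
Then for all $h\in H_2(X;\RR)$,
\begin{multline*}
D^w_X(h^{\delta-2m}x^m)=\sum_{K\in B(X)}(-1)^{\frac14(w-\La+K)^2}SW'_X(K)\\
\times\sum_{i+j+2k=\delta-2m}a_{i,j,k}\,\langle K,h\rangle^i\langle\La,h\rangle^jQ_X(h)^k,
\end{multline*}
where the $a_{i,j,k}$ are universal functions of $\chi_h(X)$, $c(X)$, $K^2$, $K\cdot\La$, $\La^2$ and $m$.
\end{thm}

The version quoted in \cite{FL7} is restricted to Seiberg--Witten simple type, but the theorem in \cite{FL5} has no such restriction. We have grouped its terms by the class $K$. The coefficients in \cite{FL5} also depend on $\delta$ and on the level $\ell=\frac14(\delta+(K-\La)^2+3\chi_h(X))$, both of which are determined by the variables above. It is also shown there that $a_{i,j,k}=0$ for $k>\ell$, which we do not use.

For a fixed $\La$, the formula covers only finitely many degrees. Restricting to $\Ker\La$, as in \cite{KMP}, removes this limitation.

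\begin{lem}
\label{lem:Hyperplane}
Assume the cobordism formula. Let $Y$ be standard, let $w-\La\equiv w_2(Y)\pmod2$ with $\La^2>0$, and let $f\in\CC[x]$. Then, as formal power series on $\Ker\La\subset H_2(Y;\CC)$,
\[
D^w_Y(f(x)e^h)=\sum_{L\in B(Y)}(-1)^{\eps(w,L)}SW'_Y(L)\,G_L\bigl(\langle L,h\rangle,Q_Y(h)\bigr),
\]
where $G_L\in\CC[[z,y]]$ depends only on $f$, $\chi_h(Y)$, $c(Y)$, $L^2$, $L\cdot\La$ and $\La^2$.
\end{lem}

\begin{proof}
By linearity we may take $f=x^m$. Consider the terms of degree $d$ in $h$, and put $\delta=d+2m$. Since $w-\La$ is characteristic, $w^2\equiv\si(Y)-\La^2\pmod4$. The listed data therefore decide whether \eqref{eq:Degree} holds. If it fails, we take the corresponding terms of $G_L$ to be zero.

If it holds, let $t$ be the least positive odd integer with $t^2\La^2+c(Y)+4\chi_h(Y)>\delta$, and apply Theorem \ref{thm:Cobordism} with $t\La$ in place of $\La$. This polynomial identity extends to complex $h$, and the terms with $j>0$ vanish on $\Ker\La$. The characteristic classes $w-t\La$ and $L$ both have square congruent to $\si(Y)$ modulo $8$. Hence
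\begin{align*}
\tfrac14(w-t\La+L)^2&\equiv\tfrac12\bigl(\si(Y)+(w-t\La)\cdot L\bigr)\\
&\equiv\eps(w,L)+\tfrac12\bigl(\si(Y)-w^2-t\La\cdot L\bigr)\pmod2.
\end{align*}
The parity of the last term depends only on $d$ and the listed data, so that sign can be absorbed into $G_L$.
\end{proof}

\section{Constraining the coefficients}
\label{sec:Coeff}

Theorem \ref{thm:Munoz} and Lemma \ref{lem:Hyperplane} both express one series as a sum over cohomology classes. We show that the two sums can be compared term by term, up to an error which the exponential form of Theorem \ref{thm:Munoz} then eliminates.

\subsection{Algebraic preliminaries}
Let $V$ be a complex vector space of finite dimension at least five, with a non-degenerate quadratic form $Q$. The polynomial $Q$ is irreducible and generates the ideal of the null cone.

We call a formal power series on $V$ \emph{negligible} if there is a constant $C$ such that, for every $d$, its homogeneous part of degree $d$ is divisible by $Q^k$ for some $k\ge(d-C)/2$. The following properties are immediate from the definition.
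\begin{itemize}
\item The negligible series form a module over $\CC[[Q]]$.
\item If $Qg$ is negligible, then so is $g$.
\item A linear vector field that annihilates $Q$ preserves negligible series.
\item A negligible series restricts to a polynomial on every null line.
\end{itemize}

For a non-zero $L\in V^*$, let $\cS_L$ be the space of finite sums of series $P\cdot G(L,Q)$, where $P$ is a polynomial on $V$ and $G\in\CC[[z,y]]$. This space depends only on the line spanned by $L$.

\begin{lem}[Separation]
\label{lem:Separation}
Let $L_1,\dots,L_s\in V^*$ be non-zero and pairwise non-proportional. If $g_j\in\cS_{L_j}$ and $\sum_jg_j=0$, then every $g_j$ is negligible.
\end{lem}

\begin{proof}
We may assume $s\ge2$. Let $p$ bound the degrees of the polynomials $P$ used to write the $g_j$, and put $C=s(p+1)$. Let $W_j(d)$ be the span of the products $PL_j^aQ^k$ of degree $d$ in which $P$ is homogeneous of degree at most $p$. The degree-$d$ part of $g_j$ lies in $W_j(d)$. It suffices to prove the following claim, which we can then apply repeatedly, dividing by $Q$ each time:
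\begin{center}
if $d\ge C$, $b_j\in W_j(d)$ and $\sum_jb_j=0$, then $b_j\in QW_j(d-2)$ for all $j$.
\end{center}

Write $b_j=R_jL_j^{d-p}+Qb'_j$, with $R_j$ homogeneous of degree $p$ and $b'_j\in W_j(d-2)$. Call a totally isotropic plane $\Pi\subset V$ \emph{good} if the restrictions of the $L_j$ to $\Pi$ are pairwise linearly independent. On a good plane we have
\[
\sum_jR_jL_j^{d-p}=0.
\]
Choose $v_l$ spanning $\Pi\cap\Ker L_l$. The operator $\partial_{v_l}^{p+1}$ annihilates $R_lL_l^{d-p}$ on $\Pi$. Therefore $\prod_{l\ne j}\partial_{v_l}^{p+1}$ annihilates $R_jL_j^{d-p}$ on $\Pi$.

Suppose that $R_j|_\Pi\ne0$. Then $R_jL_j^{d-p}$ vanishes along the line $\CC v_j$ to a finite order, which is at least $d-p>(s-1)(p+1)$. For $l\neq j$ the vector $v_l$ is transverse to this line, so each of the $(s-1)(p+1)$ derivatives lowers the order by exactly one. The result is non-zero, a contradiction. Thus $R_j$ vanishes on every good plane.

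Since $\dim V\ge5$, the group $\SO(V)$ acts transitively on the totally isotropic planes and irreducibly on $\bigwedge^2V$. It follows that these planes form an irreducible variety, and that none of the forms $L_j\wedge L_l$, $j\neq l$, vanishes on all of them. The good planes are therefore open and dense in this variety, and their union is dense in the null cone. Hence $R_j=QR'_j$ for some $R_j'$. As $R'_jL_j^{d-p}\in W_j(d-2)$, the claim follows.
\end{proof}

\begin{lem}
\label{lem:Rigidity}
Let $L\in V^*$ be non-zero.
\begin{enumerate}
\item If $P_+,P_-$ are polynomials and $e^{Q/2}(P_+e^L+P_-e^{-L})$ is negligible, then $P_+=P_-=0$.
\item If $G\in\CC[[z,y]]$ and $G(L,Q)$ is negligible, then $G$ has bounded degree in $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $P_+$ and $P_-$ are not both zero. After multiplying by $e^{-Q/2}$ and dividing by a power of $Q$, we may assume that $P_+e^L+P_-e^{-L}$ is negligible and that $Q$ does not divide both $P_+$ and $P_-$. There is then a null vector $h$ with $L(h)\ne0$ at which $P_+$ and $P_-$ do not both vanish. The function $P_+(th)e^{tL(h)}+P_-(th)e^{-tL(h)}$ must be a polynomial in $t$, which is impossible.

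(2) Among the monomials $L^iQ^k$ of degree $d$ that occur in $G(L,Q)$, take the one with least $k$. Since $Q$ does not divide $L$, the degree-$d$ part of $G(L,Q)$ is not divisible by $Q^{k+1}$. Hence $k\ge(d-C)/2$, that is, $i\le C$.
\end{proof}

\subsection{Blow-ups adapted to a class}
By a \emph{triple} $(X,w,K)$ we mean a standard four-manifold $X$, a class $w\in H^2(X;\ZZ)$, and an arbitrary $K\in\Char(X)$. For $Y=X\#r\CPb$, with exceptional classes $e_1,\dots,e_r$, let $\pi:H_2(Y;\CC)\to H_2(X;\CC)$ be the projection and put
\[
\tilde K:=K+e_1^*+\dots+e_r^*.
\]

\begin{lem}
\label{lem:Adapted}
Let $(X,w,K)$ be a triple. For every sufficiently large $r$, there are classes $\tilde w,\La\in H^2(Y;\ZZ)$ with the following properties, where $V:=\Ker\La\subset H_2(Y;\CC)$.
\begin{enumerate}
\item $\tilde w-\La\equiv w_2(Y)\pmod2$, $\La^2=2$, and $\La\cdot\tilde K=0$.
\item $n(\tilde K)=n(K)$, $SW'_Y(\tilde K)=SW'_X(K)$, and $\ga^{\tilde w}_{Y,\tilde K}=\ga^w_{X,K}\circ\pi$.
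\item Let $\cC$ be the finite set consisting of $\pm\tilde K$, the elements of $B(Y)$, and the classes $L$ with $\ga^{\tilde w}_{Y,L}\ne0$. Every $L\in\cC$ is non-zero on $V$, and $L|_V$ is proportional to $\tilde K|_V$ only when $L=\pm\tilde K$.
\item The projection $\pi$ maps $V\cap\Ker\tilde K$ onto $H_2(X;\CC)$, and this subspace contains a vector $v_0$ with $\pi(v_0)=0$ and $Q_Y(v_0)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\nu\ge0$ such that $n(L)\le\nu$ for all $L\in B(X)$ and $q^{\nu+1}\ga^w_{X,L}=0$ for all $L\in\Char(X)$. Choose $\La_0\in H^2(X;\ZZ)$ with
\[
w-\La_0\equiv w_2(X)\pmod2,\qquad \La_0^2-|\La_0\cdot K|\ge2\nu+6.
\]
The inequality can be achieved by adding a large even multiple of a class of positive square. Because $K$ is characteristic, the numbers
\[
r_\pm:=\tfrac12(\La_0^2-2\pm\La_0\cdot K)
\]
are integers, and both are at least $\nu+2$. For $r\ge r_++r_-+\nu+2$, partition $\{1,\dots,r\}$ into sets $I_+,I_-,I_0$ with $|I_\pm|=r_\pm$, and define
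\[
\La:=\La_0+\sum_{i\in I_+}e_i^*-\sum_{i\in I_-}e_i^*,\qquad \tilde w:=w+\sum_{i\in I_0}e_i^*.
\]
Every $e_i^*$ has odd coefficient in $\tilde w-\La$. Moreover, $\La^2=\La_0^2-r_+-r_-=2$ and $\La\cdot\tilde K=\La_0\cdot K-r_++r_-=0$. This proves (1). Property (2) follows from Theorem \ref{thm:SWBlowUp} and \eqref{eq:GammaBlowUp}.

Let $L\in\cC$ and let $k_i$ be the coefficient of $e_i^*$ in $L$. Each $k_i$ is odd, and $e_i\in V$ for $i\in I_0$, so $L|_V\ne0$. Theorem \ref{thm:SWBlowUp}, equation \eqref{eq:GammaBlowUp} and the choice of $\nu$ give $\sum_i(k_i^2-1)/8\le\nu$. Hence at most $\nu$ of the $k_i$ differ from $\pm1$. If $L|_V$ is proportional to $\tilde K|_V$, then $L=a\tilde K+b\La$ for some scalars $a,b$. The coefficient $k_i$ then equals $a+b$ on $I_+$, equals $a-b$ on $I_-$, and equals $a$ on $I_0$. Each of these sets has more than $\nu$ elements, so all three numbers lie in $\{\pm1\}$. This forces $b=0$ and $a=\pm1$, proving (3).

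For (4), take any $h\in H_2(X;\CC)$. Adding a multiple of some $e_i$ with $i\in I_+$ moves it into $V$. Adding a multiple of some $e_j$ with $j\in I_0$ then moves it into $V\cap\Ker\tilde K$. Finally, take $v_0=e_j-e_{j'}$ for distinct $j,j'\in I_0$.
\end{proof}

\subsection{Universality of the coefficients}
Part (1) of the next proposition recovers the shape found in \cite{MuNon}, where it is obtained without the cobordism formula. We include a proof because it is short in our setting. Parts (2) and (3) are the new points.

\begin{prop}
\label{prop:Key}
Assume the cobordism formula and let $(X,w,K)$ be a triple.
\begin{enumerate}
\item The polynomial $\ga^w_{X,K}$ is constant, and so is an element of $\cM$.
\item If $SW'_X(K)=0$, then $\ga^w_{X,K}=0$.
\item If $(X',w',K')$ is a triple with $\chi_h(X')=\chi_h(X)$ and $n(K')=n(K)$, then
\[
SW'_{X'}(K')\,\ga^w_{X,K}=SW'_X(K)\,\ga^{w'}_{X',K'}.
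\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $Y,\tilde w,\La,V,\cC$ from Lemma \ref{lem:Adapted}. The form $Q:=Q_Y|_V$ is non-degenerate because $\La^2\ne0$, and $\dim V\ge5$. We regard cohomology classes as linear forms on $V$, and abbreviate
\[
\beta_L:=2(-1)^{\eps(\tilde w,L)}\vartheta^{-c(Y)}\ga^{\tilde w}_{Y,L},\qquad s:=(-1)^{\eps(\tilde w,\tilde K)}SW'_X(K).
\]
Let $M$ be any integer exceeding the degree in $\la$ of all the polynomials $p_L^-$ for $(Y,\tilde w)$. Call $f\in\CC[x]$ \emph{admissible} if it is divisible by $(x+2)^M$. For $\beta\in\cM$,
\begin{equation}
\label{eq:Detect}
[f(u)\beta]_{q^0}=0\ \text{ for all admissible }f\quad\Longrightarrow\quad\beta=0.
\end{equation}
Indeed, if the lowest power of $q$ in $\beta$ is $q^{-j}$, then $f=(x+2)^M(x-2)^j$ gives a non-zero value.

\smallskip
\emph{Step 1: Isolating $\pm\tilde K$.}
For admissible $f$, the operator $f(\partial_\la)$ annihilates $\cD_-$. Lemma \ref{lem:Gamma} then gives, on $V$,
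\begin{equation}
\label{eq:EL}
D^{\tilde w}_Y(f(x)e^h)=\sum_{L\in\cC}A_L,\qquad A_L:=\bigl[f(u)\beta_Le^{TQ+\mu L}\bigr]_{q^0}.
\end{equation}
Each $A_L$ has the form $P_Le^{Q/2+L}$ for a polynomial $P_L$, and so lies in $\cS_L$.

Subtract the identity of Lemma \ref{lem:Hyperplane} from \eqref{eq:EL}, and group the terms according to the line in $V^*$ spanned by $L$. By Lemma \ref{lem:Adapted}(3), the group containing $\tilde K$ involves only $\pm\tilde K$. These two classes have the same square and are orthogonal to $\La$, so Lemma \ref{lem:Hyperplane} assigns them the same series $G_{\tilde K}$. Also,
\[
\tilde w\cdot\tilde K=(\tilde w-\La)\cdot\tilde K\equiv\tilde K^2\equiv c_1^2(Y)\pmod2,
\]
so \eqref{eq:Conj} gives $(-1)^{\eps(\tilde w,-\tilde K)}SW'_Y(-\tilde K)=(-1)^{c(Y)}s$. Define
\[
G(z,y):=G_{\tilde K}(z,y)+(-1)^{c(Y)}G_{\tilde K}(-z,y).
\]
Since $\La^2=2$ and $\La\cdot\tilde K=0$, the series $G$ depends only on $f$, $\chi_h(X)$, $c(Y)$ and $n(K)$. Lemma \ref{lem:Separation} shows that
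\begin{equation}
\label{eq:Isolated}
A_{\tilde K}+A_{-\tilde K}-s\,G(\tilde K,Q)\quad\text{is negligible.}
\end{equation}

\smallskip
\emph{Step 2: Proof of \textup{(1)}.}
Let $v_0$ be as in Lemma \ref{lem:Adapted}(4) and let $v\in V\cap\Ker\tilde K$. The linear vector field
\[
\xi:=(v_0\cdot h)\,\partial_v-(v\cdot h)\,\partial_{v_0}
\]
on $V$ annihilates both $Q$ and $\tilde K$. Applying it to \eqref{eq:Isolated}, we find that
\[
e^{Q/2}\bigl((\xi P_{\tilde K})e^{\tilde K}+(\xi P_{-\tilde K})e^{-\tilde K}\bigr)
\]
is negligible. Lemma \ref{lem:Rigidity}(1) gives $\xi P_{\tilde K}=0$, that is,
\[
\bigl[f(u)(\xi\beta_{\tilde K})e^{TQ+\mu\tilde K}\bigr]_{q^0}=0.
\]
This holds for every admissible $f$. Applying \eqref{eq:Detect} to each Taylor coefficient and cancelling the exponential, we obtain $\xi\beta_{\tilde K}=0$ on $V$.

By Lemma \ref{lem:Adapted}(2), $\beta_{\tilde K}$ is a unit multiple of $\ga^w_{X,K}\circ\pi$, so $\partial_{v_0}\beta_{\tilde K}=0$. The linear form $v_0\cdot h$ is non-zero on $V$, and hence $\partial_v\beta_{\tilde K}=0$ on $V$. By Lemma \ref{lem:Adapted}(4), $\pi(V)=H_2(X;\CC)$ and $\pi(v)$ is arbitrary. So every directional derivative of $\ga^w_{X,K}$ vanishes.

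\smallskip
\emph{Step 3: Proof of \textup{(2)}.}
Part (1) now holds for all triples, so both $\beta_{\tilde K}$ and $\beta_{-\tilde K}$ are constant. Thus $A_{\tilde K}+A_{-\tilde K}=F(\tilde K,Q)$, where
\[
F(z,y):=\bigl[f(u)e^{Ty}(\beta_{\tilde K}e^{\mu z}+\beta_{-\tilde K}e^{-\mu z})\bigr]_{q^0}.
\]
By \eqref{eq:Isolated} and Lemma \ref{lem:Rigidity}(2),
\begin{equation}
\label{eq:Bounded}
F(z,0)-s\,G(z,0)\quad\text{is a polynomial in }z.
\end{equation}
On the other hand, $F(z,0)=\rho_+(z)e^z+\rho_-(z)e^{-z}$, where $\rho_\pm$ are polynomials and $\rho_+(0)=[f(u)\beta_{\tilde K}]_{q^0}$. If $s=0$, then \eqref{eq:Bounded} forces $\rho_+=0$. Hence $\beta_{\tilde K}=0$ by \eqref{eq:Detect}, and so $\ga^w_{X,K}=0$.

\smallskip
\emph{Step 4: Proof of \textup{(3)}.}
Carry out the same construction for $(X',w',K')$, marking the resulting objects with primes. Lemma \ref{lem:Adapted} allows any large number of blow-ups, so we can arrange that $c(Y')=c(Y)$. Take $M$ large enough for both manifolds, and use the same admissible $f$ for both. Then $G'=G$ by Step 1.

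By \eqref{eq:Bounded}, the function
\[
s'F(z,0)-sF'(z,0)=(s'\rho_+-s\rho'_+)e^z+(s'\rho_--s\rho'_-)e^{-z}
\]
is a polynomial. Therefore $s'\rho_+=s\rho'_+$. Evaluating at $z=0$ and applying \eqref{eq:Detect} yields $s'\beta_{\tilde K}=s\beta'_{\tilde K'}$. Assertion (3) follows on cancelling the common factor $2(-1)^{\eps(\tilde w,\tilde K)+\eps(\tilde w',\tilde K')}\vartheta^{-c(Y)}$.
\end{proof}

\section{Proofs of main results}
\label{sec:Proofs}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Fix $\chi\ge2$. Let $\mathcal N$ be the set of integers $n(K)$, where $K\in B(X)$ and $X$ ranges over the standard four-manifolds with $\chi_h(X)=\chi$. By Proposition \ref{prop:Key}, there are elements $\ga_n\in\cM$ for $n\in\mathcal N$, defined over $\QQ$, such that for every such $X$ and every $w$,
\[
\ga^w_{X,K}=\begin{cases}SW'_X(K)\,\ga_{n(K)}&\text{if }K\in B(X),\\0&\text{otherwise.}\end{cases}
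\]

Let $K\in B(X)$ and $n=n(K)$. The class $K+3e^*$ on $\widetilde X$ has $n(K+3e^*)=n-1$, and \eqref{eq:GammaBlowUp} gives
\[
\ga^w_{\widetilde X,K+3e^*}=SW'_X(K)\,q\ga_n.
\]
If $n\ge1$, then $SW'_{\widetilde X}(K+3e^*)=SW'_X(K)$ by Theorem \ref{thm:SWBlowUp}. Hence $n-1\in\mathcal N$ and $\ga_{n-1}=q\ga_n$. If $n=0$, then $K+3e^*\notin B(\widetilde X)$, and hence $q\ga_0=0$.

It follows that $q^{n+1}\ga_n=0$ for all $n\in\mathcal N$. So $\ga_n=q^{-n}\phi_n$ for a series $\phi_n\in\QQ[[q]]$ that is unique modulo $q^{n+1}$. The relation $\ga_{n-1}=q\ga_n$ says that $\phi_n\equiv\phi_{n-1}\pmod{q^n}$. Consequently there is a single $\Phi_\chi\in\QQ[[q]]$ such that
\begin{equation}
\label{eq:GammaFinal}
\ga^w_{X,K}=SW'_X(K)\,q^{-n(K)}\Phi_\chi
\end{equation}
for all triples with $\chi_h(X)=\chi$. By Lemma \ref{lem:Gamma},
\begin{equation}
\label{eq:Dplus}
\cD_+(h,\la)=2\sum_{K\in B(X)}(-1)^{\eps(w,K)}SW'_X(K)
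\left[\frac{\Phi_\chi\,e^{\la u+TQ_X(h)+\mu\langle K,h\rangle}}{q^{n(K)}\,\vartheta^{c(X)}}\right]_{q^0}.
\end{equation}
In the degrees \eqref{eq:Degree}, the Donaldson invariants are read off from the Taylor coefficients of $2\cD_+$. This gives \eqref{eq:Main}.

It remains to compute $\Phi_\chi(0)$. If $X$ has Seiberg--Witten simple type, then the brackets in \eqref{eq:Dplus} are evaluated by setting $q=0$, and all the $p_K$ and $p_K^-$ are constants. The operator $1+\frac12\partial_\la$ then doubles $\cD_+$ and annihilates $\cD_-$. Hence
\begin{equation}
\label{eq:SimpleCase}
D^w_X\bigl((1+\tfrac x2)e^h\bigr)=\Phi_\chi(0)\,2^{2-c(X)}e^{Q_X(h)/2}\sum_{K\in B(X)}(-1)^{\eps(w,K)}SW'_X(K)e^{\langle K,h\rangle}.
\end{equation}
The simply connected, relatively minimal elliptic surface $E(\chi)$ without multiple fibers is standard and has $\chi_h=\chi$. It has Seiberg--Witten simple type, its set of basic classes is non-empty, and it satisfies \eqref{eq:W} by \cite{FSRat}. Comparing \eqref{eq:W} with \eqref{eq:SimpleCase} gives $\Phi_\chi(0)=1$.
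\end{proof}

\begin{rmk}
\label{rmk:Limit}
Choose any series $g_\chi\in1+t\QQ[[t]]$ for each $\chi\geq 2$, and replace the Donaldson invariants by the functionals
\[
z\mapsto D^w_X\bigl(g_{\chi_h(X)}(x^2-4)\,z\bigr).
\]
These are well defined because $X$ has finite type. They still satisfy \eqref{eq:Degree} and Theorems \ref{thm:Munoz} and \ref{thm:FS}, and they are unchanged for manifolds of simple type. They satisfy \eqref{eq:Main} with $\Phi_\chi$ replaced by $g_\chi(u^2-4)\Phi_\chi$, which is an arbitrary element of $1+q\QQ[[q]]$. By the sign computation in Lemma \ref{lem:Hyperplane}, any formula of the form \eqref{eq:Main} is an instance of Theorem \ref{thm:Cobordism} as we have stated it.

The facts we have used therefore give no further information about $\Phi_\chi$. Mu\~noz notes a similar freedom for the series in \cite{MuNon}. To identify $\Phi_\chi$ with the series of Moore and Witten, one would need more information about the coefficients $a_{i,j,k}$ than their universality. We leave this open.
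\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:Main}]
Under Hypothesis \ref{hyp:Gluing} the cobordism formula holds, and hence so does \eqref{eq:GammaFinal}. The series $\Phi_\chi$ is a unit, and $u^2-4$ is $q$ times a unit. Therefore
\[
(u^2-4)^j\ga^w_{X,K}\ne0\quad\Longleftrightarrow\quad K\in B(X)\ \text{ and }\ j\le n(K).
\]
Inserting $(x^2-4)^j$ in the Donaldson invariant multiplies the integrand of \eqref{eq:Gamma} by $(u^2-4)^j$, and $\cD_+$ determines $\cD_-$. This proves (1) and (2).

Given the intersection form, \eqref{eq:Main} computes $D^w_X$ from $SW'_X$. Conversely, $D^w_X$ determines each $\ga^w_{X,K}$ by Lemma \ref{lem:Gamma}. By \eqref{eq:GammaFinal}, $SW'_X(K)$ is the coefficient of $q^{-n(K)}$ in $\ga^w_{X,K}$ whenever $n(K)\ge0$, and it is zero when $n(K)<0$. This proves (3).

By (2), the order of finite type is at most one exactly when $n(K)=0$ for all $K\in B(X)$. So the two simple type conditions are equivalent. When they hold, the basic classes agree by (1) and satisfy $K^2=c_1^2(X)$, and \eqref{eq:SimpleCase} becomes \eqref{eq:W}. This proves (4).
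\end{proof}

\end{document}
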